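\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\sS}{\mathscr S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
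\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\EL}{EL}

\title{Plane Partitions with Inhomogeneous Volume Weights:\\ Local Statistics and Gaussian Free Field Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study plane partitions, and more generally lozenge tilings of simply connected domains, in which the weight of a cube depends on its position. For every bounded, Riemann integrable weight profile we show that the local statistics at each liquid point are given by the ergodic Gibbs measure of the local slope. For an explicit open class of profiles, which contains all piecewise smooth profiles depending only on the diagonal, we prove that on every simply connected lattice polygon the height fluctuations converge to the Dirichlet Gaussian free field of the limit shape. This proves the Kenyon--Okounkov conjecture for the $q^{\mathrm{Volume}}$ measure on all such polygons, and it gives the fluctuations of Muttalib--Borodin plane partitions in a box. For an arbitrary smooth profile we obtain the free field near every liquid point. The proof uses no formula for the correlation kernel of the model. It rests on a linear identity for resampling dynamics, valid for all weights, which we use in the three lattice directions at once.
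\end{abstract}

\section{Introduction}

In this paper, we study the fluctuations of random plane partitions around their limit shape when the weight of a cube varies with its position. We allow general boundary conditions and weights for which no exact solution is known.

Limit shapes of random tilings are described by the variational principle of Cohn, Kenyon and Propp \cite{CKP}. Kenyon and Okounkov \cite{KO} computed them for polygons under the $q^{\mathrm{Volume}}$ measure, and conjectured that the fluctuations in the liquid region form a Gaussian free field. For the \emph{uniform} measure this was proved for a class of domains without frozen regions \cite{Ken}, for trapezoids \cite{Pet}, for gluings of trapezoids \cite{BG,BGG}, and for polygons with one top side \cite{H20}. Recently Huang \cite{H26} proved it for polygons whose sides cycle through the three lattice directions, when the liquid region is connected and no interior height is forced. The local statistics of the uniform measure on general domains were determined by Aggarwal \cite{Agg}.

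Less is known with volume weights. The results we are aware of concern special geometries, in which the model is a Schur or Macdonald process or satisfies loop equations \cite{OR,Ahn,ARV,DK,GH}. One such model is the Muttalib--Borodin plane partition \cite{BO}, in which cubes on the two sides of the main diagonal have different weights. Husson, Mazzuca and Occelli \cite{HMO} proved a large deviation principle for its slices, found their limit shapes, and proposed the fluctuations as a next problem.

\medskip
We treat such weights on general domains. Our results are the following.
\begin{itemize}[itemsep=1pt]
\item \textit{Local statistics}: they depend only on the slope of the limit shape, for any bounded profile and any domain.
\item \textit{Global fluctuations}: they form the Dirichlet free field on every lattice polygon, for an open class of profiles that includes the $q^{\mathrm{Volume}}$ and Muttalib--Borodin weights.
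\item \textit{Local fluctuations}: for every smooth profile and every domain, the free field appears around each liquid point.
\end{itemize}

\paragraph{Tilings and weights.} Let $e_1,e_2,e_3$, with sum zero, generate the triangular lattice. We write $\partial_k$ for the derivative along $e_k$, and we normalize area so that there is one vertex per unit area. Let $t_k$ be the linear function with $t_k(e_k)=0$ and $t_k(e_{k\pm1})=\pm1$. A lattice line $t_k=\mathrm{const}$ is a \emph{$k$-column}. A \emph{box} is a set $\{t_1\in J_1,\ t_2\in J_2\}$ with $J_1,J_2$ intervals, and $Q_r(z)$ is the box of side $r$ centred at $z$.

In a lozenge tiling, an edge $(x,x+e_k)$ carries a \emph{particle} if it is the short diagonal of a lozenge. The height function has increment $h(x+e_k)-h(x)=2/3$ on such edges and $-1/3$ on the others. Adding a cube to the corresponding stack raises $h$ by $1$ at one vertex; we call this a \emph{flip}.

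Let $\Omega$ be a bounded simply connected domain whose boundary is a piecewise smooth simple curve. Let $R_N$ be simply connected tileable regions such that $R_N/N$ converges to $\Omega$ and the rescaled boundary heights converge. For a bounded, Riemann integrable function $V$, the \emph{profile}, we consider the measure on tilings of $R_N$ given by
\begin{equation}\label{eq:measure}
\P(h)\propto\exp\Big(-\frac1N\sum_x V(x/N)\,h(x)\Big).
\end{equation}
A constant $V$ gives the $q^{\mathrm{Volume}}$ measure with $q=e^{-V/N}$. The diagonals of a plane partition are the $3$-columns. The weight $(aq^{(\eta+\theta)/2})^{\mathrm{CentralVol}}q^{\eta\,\mathrm{LeftVol}+\theta\,\mathrm{RightVol}}$ of \cite{HMO}, with $q=e^{-\beta/N}$ and $a=q^\alpha$, therefore corresponds to a step function of $t_3$. It equals $\beta\eta$ on one side, $\beta\theta$ on the other, and $\beta(\alpha+\frac{\eta+\theta}2)$ on the central diagonal.

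\paragraph{Limit shape.} The \emph{slope} of a function $H$ is the triple $\rho_k=\frac13+\partial_kH$. We call $H$ \emph{admissible} if its slope lies a.e.\ in the triangle $\cT=\{\rho_k\ge0,\ \sum\rho_k=1\}$. Put
\[
\sigma(\rho)=\frac1\pi\sum_k\int_0^{\pi\rho_k}\log(2\sin s)\,ds .
\]
By \cite{CKP}, outside an event of probability $e^{-cN^2}$ the rescaled height function is uniformly close to a minimizer of $\int_\Omega(\sigma(\rho)+VH)$ with the limiting boundary values. We fix a minimizer $H$. The \emph{liquid region} $\cL$ is the largest open set on which $H$ is $C^1$ with slope in the interior $\cT^\circ$. By strict convexity of $\sigma$ on $\cT^\circ$, all minimizers have the same gradient on $\cL$. There $H$ solves
\begin{equation}\label{eq:EL}
\EL(H):=\sum_k\partial_k\log\sin(\pi\rho_k)=V,\qquad\text{with linearization}\quad Lu=\pi\sum_k\partial_k\big(\cot(\pi\rho_k)\,\partial_ku\big).
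\end{equation}
For $f\ge0$ with compact support in $\cL$, let $Gf$ be the minimal nonnegative solution of $-Lu=f$, and extend $G$ by linearity. The \emph{Dirichlet free field of $L$} is the centred Gaussian field $X$ with $\Var X(f)=\int fGf$. The coefficient matrix of $L$ has determinant $\pi^2$. Hence $\sqrt\pi X$ is the standard free field in the conformal structure defined by that matrix, which for constant $V$ is the structure of \cite{KO}.

For $\rho\in\cT^\circ$ we denote by $\mu_\rho$ the ergodic Gibbs measure of slope $\rho$ \cite{She,KOS}.

\subsection{Main results and techniques: Local Laws and Resampling Dynamics}

\textbf{Our first result} requires nothing further of the weights.

\begin{theorem}[Local statistics]\label{thm:local}
If $x_N/N\to z\in\cL$, then the tiling seen from $x_N$ converges in law to $\mu_{\rho(z)}$.
\end{theorem}

For the fluctuations we use profiles of the form
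\begin{equation}\label{eq:V}
V=V_0+V_1(t_3),\qquad V_0\in C^\infty(\R^2),\quad V_1\text{ bounded, and smooth outside a finite set}.
\end{equation}
The lines $t_3=\mathrm{const}$ on which $V_1$ is not smooth are called \emph{jump lines}.

\begin{definition}\label{def:stable}
A profile \eqref{eq:V} is \emph{stable} on $\Omega$ if, for both orderings $(k,j)$ of $\{1,2\}$, there is a positive $\gamma_k\in C^\infty(\R^2)$ with $\partial_k\gamma_k=V_0\gamma_k$ everywhere and
\[
\partial_j\partial_3\gamma_k>\sup|V_1|\cdot|\partial_3\gamma_k|\quad\text{on }\overline\Omega .
\]
\end{definition}

If $V_0=0$ the profile is stable on every domain: take $\gamma_k=A-e^{bt_k}$ near $\overline\Omega$, with $b>\sup|V_1|$ and $A$ large. Stability persists under perturbations of $V_0$ that are small in $C^2$. Finally, every profile \eqref{eq:V} is stable on $Q_\delta(z)$ for small $\delta$: multiply any positive solution $\gamma_k$ by a function of $t_k$ equal to $2-\delta^{-2}(t_k-t_k(z))^2$ near the box.

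For bounded $f$ with compact support in $\cL$ we set
\[
X_N(f)=\sum_xf_x\,\big(h(x)-\E h(x)\big),\qquad f_x=\int_{Q_{1/N}(x/N)}f .
\]
We call $\Omega$ a \emph{lattice polygon} if its sides are parallel to the $e_k$, and the limiting boundary heights have $\rho_k=0$ along the sides parallel to $e_k$. This is the case when the $R_N$ are polygons with the same sequence of sides. \textbf{Our main result} is the following.

\begin{theorem}[Gaussian free field]\label{thm:gff}
Let $V$ be stable on $\Omega$.
\begin{enumerate}
\item Suppose that $\Omega$ is a lattice polygon, or a box with arbitrary boundary heights. Then $X_N$ converges to the Dirichlet free field of $L$ on $\cL$, in the sense of finite-dimensional distributions and of covariances.
\item For any $\Omega$ and any boundary heights, the variables $X_N(f)$ have bounded variance. For $\psi\in C_c^\infty(\cL)$ the variables $X_N(L\psi)$ converge jointly to centred Gaussians of variance $-\int\psi L\psi$.
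\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:diag}
On every lattice polygon, the fluctuations converge to the Dirichlet free field for every bounded, piecewise smooth profile $V=V_1(t_3)$. This includes the $q^{\mathrm{Volume}}$ measure with $q=e^{-c/N}$ for every $c\in\R$, and Muttalib--Borodin plane partitions with a ceiling of height proportional to $N$.
\end{cor}

\begin{cor}\label{cor:any}
Let $V$ be any profile \eqref{eq:V}, let $\Omega$ be any domain, and let $z\in\cL$. For all small $\delta$, the conditional law of the height function in $NQ_\delta(z)$ given its values outside, centred by its conditional mean, converges in probability to the Dirichlet free field of $L$ on $Q_\delta(z)$.
\end{cor}

Both corollaries follow from Theorem \ref{thm:gff}(i) and the examples above. For the second, apply the theorem to each sequence of boundary heights on the box that converges to $H$ up to a constant.

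\begin{remark}
No assumption is made on the arctic curve or on the connectedness of $\cL$. For $V=0$, part (i) gives a different proof of the theorem of \cite{H26}. Part (ii) identifies the limit only modulo $L$-harmonic functions, and for profiles that are not stable we obtain only Corollary \ref{cor:any}. Some restriction on $V$ should be necessary in part (i). A general profile can create frozen islands, whose heights are expected to add a discrete component, as holes do in \cite{BGG}.
\end{remark}

We now describe the proofs and the earlier ideas that enter them.

\paragraph{Local law.} Following the multiscale strategy of \cite{Agg}, we show that the height function is nearly affine at all scales. In a box of side $M$ the weights change the entropy per site by $O(M/N)$. So the height function is an almost minimizer of the \emph{unweighted} functional, and Savin's theorem on flat solutions \cite{Sav} applies. Theorem \ref{thm:local} then follows from the uniform case \cite{Agg}.

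\paragraph{Resampling dynamics.} Luby, Randall and Sinclair \cite{LRS} introduced a dynamics for uniform tilings in which particles make long jumps along their columns. Wilson \cite{Wil} observed that its column sums obey the heat equation, and Laslier and Toninelli \cite{LT1,LT2} found its mobility and hydrodynamic equation. Lemma \ref{lem:flip} extends Wilson's identity to arbitrary weights. Each of the three directions then supplies a family of test functions on which the generator acts exactly.

Naddaf and Spencer \cite{NS} derived the free field for convex gradient models by homogenizing an operator attached to a dynamics. Our approach is in the same spirit, but it solves no corrector problem. We prove an Einstein relation, which says that the three dynamics have the same linear response. We then use the fact that the three exact families together approximate any smooth function to second order.

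\medskip
Section \ref{sec:local} proves Theorem \ref{thm:local}. Section \ref{sec:dyn} introduces the dynamics, Section \ref{sec:einstein} proves the Einstein relation, and Section \ref{sec:gff} proves Theorem \ref{thm:gff}. Constants $c,C$ may depend on $V$, on $\Omega$ and on the compact sets under discussion, but not on $N$.

\section{Local law and local statistics of the plane partition}\label{sec:local}

In this section, we prove Theorem \ref{thm:local}. The profile is only assumed to be bounded and Riemann integrable.

Height functions with given boundary values form a distributive lattice connected by flips, and \eqref{eq:measure} is a product over vertices. Hence the FKG inequality holds, and conditional laws are increasing in the boundary values. In particular, two boundary conditions at distance at most $m\in\mathbb N$ can be coupled at distance at most $m$.

A function is \emph{$(\eps,\rho)$-flat} in $Q_r(z)$ if it is within $\eps r$ of an affine function of slope $\rho$ there. Let $Q$ be the unit box, and let $\cF(f)$ be the integral over $Q$ of $\sigma$ at the slope of $f$. Given a height function $h$ on a box of side $M$, put $\ell=\lfloor M^{1/2}\rfloor$. Extend $h$ admissibly to the plane, average it over translates by $Q_\ell(0)$, and rescale by $M$. We call the resulting admissible function $\tilde h$.

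\begin{lem}\label{lem:count}
There is $c>0$ such that the following holds for large $M$.
\begin{enumerate}
\item Up to additive constants, at most $\exp(M^2(-a+M^{-c}))$ height functions have $\cF(\tilde h)\ge a$.
\item For any admissible $f$ on $Q$, at least $\exp(M^2(-\cF(f)-M^{-c}))$ height functions are, after rescaling, within $M^{-1/16}$ of $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Give the three lozenges weights $a_1,a_2,a_3>0$ with maximum $1$. In a cell of side $\ell$, specify the lozenges along the boundary; there are $e^{O(\ell)}$ choices. By Kasteleyn's theorem, the weighted number of tilings of the rest is the modulus of a minor of the adjacency matrix of a honeycomb torus of side $\ell+O(1)$, with $O(\ell)$ rows and columns deleted. The singular values of this matrix are the values of $|P|=|a_1+a_2z+a_3z'|$ at roots of unity. So the minor is at most
\[
\ell^{O(\ell)}\prod\max(|P|,\ell^{-1/2})\le\exp(\ell^2\mathcal R+C\ell^{3/2}),
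\]
where $\mathcal R$ is the mean of $\log|P|$ over the unit torus. We have $\inf_a(\mathcal R-\sum\rho_k\log a_k)=-\sigma(\rho)$ by \cite{KOS}, and $\sigma$ is $\frac12$-H\"older. Thus at most $\exp(-\ell^2\sigma(\rho)+C\ell^{3/2})$ patterns on a cell have mean slope $\rho$.

The slope of $\tilde h$ at a point is the mean slope of the cell centred there. If $\cF(\tilde h)\ge a$, then for one of the $\ell^2$ grids of cells the average of $\sigma(\text{mean slope})$ is at least $a-CM^{-1/4}$. We sum over the grids and over the polynomially many mean slopes of each cell. The incomplete cells contribute a factor $e^{O(M\ell)}$.

(ii) Let $\lambda=M^{-1/15}$. Extend $f$, mollify it at scale $\lambda$, and multiply its deviation from a constant by $1-\lambda$. The result $\phi$ satisfies $|\phi-f|\le C\lambda$, $|D^2\phi|\le C/\lambda$ and $\rho_k\ge\lambda/3$. By convexity, $\cF(\phi)\le\cF(f)+C\lambda$. Take cells of side $\ell$ separated by corridors of width $\ell^{5/6}$, and let $\rho$ be the slope of $\phi$ at the centre of a cell.

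Under $\mu_\rho$ the particles on a column form a discrete sine process, so their number in a segment is a sum of independent Bernoulli variables. Hence the height function on the cell is within $\ell^{2/3}$ of a plane of slope $\rho$, outside probability $Ce^{-c\ell^{1/3}}$. The entropy of $\mu_\rho$ on the cell is at least $-\ell^2\sigma(\rho)-C\ell$. So there are at least $\exp(-\ell^2\sigma(\rho)-C\ell)$ such patterns, and each can be placed within $C\ell^{2/3}$ of the rescaled $\phi$. Since $\lambda\ell^{5/6}\gg\ell^{2/3}$, any choice of patterns in the cells satisfies the Lipschitz condition for extension to a height function. Multiplying over the cells proves (ii).
\end{proof}

\begin{lem}[Improvement of flatness]\label{lem:flat}
Let $\cK\subset\cT^\circ$ be compact. There are $\eps_0,c,C,M_0>0$ and $\vartheta\in(0,1)$ such that the following holds for $\eps\le\eps_0$ and $\rho\in\cK$.
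\begin{enumerate}
\item If $H$ is $(\eps,\rho)$-flat in $Q_r(z)\subset\Omega$, then it is $(\eps',\rho')$-flat in $Q_{\vartheta r}(z)$, with $\eps'=\eps/2+Cr^c$ and $|\rho'-\rho|\le C\eps'$.
\item Let $M\ge M_0$. Condition on the heights outside the interior of $Q_M(x)\subset R_N$, and suppose that the boundary values are within $\eps M$ of a plane of slope $\rho$. With probability at least $1-e^{-M}$, $h$ is $(\eps',\rho')$-flat in $Q_{\vartheta M}(x)$, with $\eps'=\eps/2+C(M/N)^c+CM^{-c}$ and $|\rho'-\rho|\le C\eps'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\hat H$ minimize $\cF$ for boundary values within $\eps$ of a plane of slope $\rho$. By comparison with planes, $\hat H$ is within $\eps$ of that plane in $Q$. Comparing $\hat H$ with its minimum or maximum with a test function shows that it is a viscosity solution of $\EL=0$, for test functions with slope in $\cT^\circ$. Multiply this equation by a cutoff in the slope that equals $1$ near $\rho$. It becomes degenerate elliptic everywhere, and smooth and uniformly elliptic near the plane. By \cite[Theorem 1.1]{Sav}, a viscosity solution of such an equation that is uniformly close to the plane is $C^{2,\alpha}$-close to it in the interior. Linear estimates then show that $\hat H$ is within $C\eps$ of the plane in $C^2(\frac12Q)$.

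Suppose now that $\hat H$ minimizes $\cF$ in a convex class containing $f$, and that $\cF(f)\le\cF(\hat H)+\omega$. We have $\cF(\frac{f+\hat H}2)\ge\cF(\hat H)$, and $\sigma$ is uniformly convex on compact subsets of $\cT^\circ$. This gives $\int_{\frac12Q}|\nabla f-\nabla\hat H|^2\le C\omega$. As the gradients are bounded, Morrey's inequality shows that $f-\hat H$ has oscillation at most $C\omega^{1/4}$ on $\frac12Q$. Fixing $\vartheta$ small, we conclude that
\begin{equation}\label{eq:almost}
f\text{ is }(\eps/2+C\omega^{1/4},\rho')\text{-flat in }\vartheta Q,\qquad|\rho'-\rho|\le C\eps .
\end{equation}
For (i), apply this to the rescaled $H$, with $\omega=Cr$.

For (ii), let $\mathcal A(s)$ be the class of admissible functions on $Q$ within $s$ of the rescaled boundary values on $\partial Q$. Put $m(s)=\min_{\mathcal A(s)}\cF$ and $\kappa=M^{-1/40}$. The function $m$ is convex and bounded on $[0,\infty)$, so $m(\kappa-\kappa^2)\le m(\kappa+\kappa^2)+C\kappa$.

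Let $h'$ be sampled with the weight \eqref{eq:measure} among the height functions whose rescaling lies in $\mathcal A(\kappa)$. Its law is a mixture of laws with fixed boundary values, so it can be coupled with $h$ at distance at most $\kappa M+1$. The weights of these height functions differ by factors at most $e^{CM^3/N}$. By Lemma \ref{lem:count}(ii), their number is at least $\exp(M^2(-m(\kappa-\kappa^2)-M^{-c}))$. By Lemma \ref{lem:count}(i), with probability at least $1-e^{-M}$,
\[
\cF(\tilde h')\le m(\kappa+\kappa^2)+C(M/N+M^{-c}).
\]
Since $\tilde h'\in\mathcal A(\kappa+\kappa^2)$, we may apply \eqref{eq:almost} to the minimizer in this class, with $\eps+2\kappa$ in place of $\eps$.
\end{proof}

The errors in Lemma \ref{lem:flat} are summable over geometric scales, so the lemma can be iterated. Part (i) gives the following statement.
\begin{itemize}
\item[(F)] If $H$ is sufficiently flat in a sufficiently small box, with slope in $\cK$, then the concentric box of half the side lies in $\cL$. There $H$ is $C^{1,\alpha}$, and its slope stays in a fixed compact subset of $\cT^\circ$.
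\end{itemize}
For part (ii) we start the iteration at scale $\delta N$, where flatness holds by the variational principle. We obtain the local law.

\begin{proposition}\label{prop:law}
For compact $K\subset\cL$ and $\eps>0$ there are $\delta,c,M_0>0$ with the following property. If $N$ is large, $x\in NK$ and $M_0\le M\le\delta N$, then $h$ is $(\eps,\rho(x/N))$-flat in $Q_M(x)$ with probability at least $1-e^{-cM}$. In particular, a segment of length $n$ of a $k$-column, starting in $NK$, carries no particle with probability at most $Ce^{-cn}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose $M_N\to\infty$ with $M_N^3/N\to0$. By Proposition \ref{prop:law}, with probability tending to one the rescaled boundary values on $Q_{M_N}(x_N)$ are within $o(1)$ of a plane of slope $\rho(z)$. Given these values, the law inside is within $o(1)$ of the uniform law in total variation. The main theorem of \cite{Agg} states that, for uniform tilings of domains with convergent boundary heights, the local statistics at a liquid point converge to $\mu_\rho$, where $\rho$ is the slope of the limit shape at that point. Here that limit shape is the plane.
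\end{proof}

\section{The resampling dynamics: contraction and scores}\label{sec:dyn}

In this section, we define the three dynamics and derive the estimates that replace exact formulas. From now on $V$ is stable.

We first record the regularity of $H$. By (F) and \eqref{eq:EL}, $H\in W^{2,p}_{\rm loc}(\cL)$ for all $p<\infty$, and $H$ is smooth off the jump lines. Since $L\partial_3H=\partial_3V_0$, the function $\partial_3H$ is locally $C^{1,\alpha}$. The remaining second derivative of $H$ is then bounded by \eqref{eq:EL}. So the coefficients of $L$ are locally Lipschitz.

We allow any set of vertices to be \emph{frozen}, that is, conditioned upon; the others are \emph{free}. We write $\nabla_xF(h)=F(h+\one_x)-F(h)$ whenever $x$ can be raised, and $\|\nabla F\|_\infty$ for the largest modulus of these gradients. We put $[\phi]=\sum_{x\text{ free}}\phi(x)h(x)$. The symbols $\ip\cdot\cdot$ and $\|\cdot\|$ refer to $L^2(\P)$. For a set $B$ of vertices, $\Pi_B$ is the conditional expectation given the heights outside $B$. For $B\subset\R^2$ we use the vertices of $NB$.

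\subsection{The linear identity}

Fix a direction $k$, and let $i,j$ be the other two. Given the heights off a $k$-column, each of its vertices has at most two possible heights, \emph{low} and \emph{high}. The vertices that have two form maximal intervals, which we call \emph{slots}. A slot of $n$ vertices has exactly one particle, on one of the $n+1$ edges of the column that touch it. The vertices beyond the particle, in the direction $e_k$, are high and the others are low. Different slots of a column are conditionally independent.

Identify edges with their midpoints. A function $w$ on the edges of direction $e_k$ is \emph{adapted} if
\[
w(x+\tfrac12e_k)=e^{V(x/N)/N}\,w(x-\tfrac12e_k).
\]
An adapted function remains adapted after multiplication by any function of $t_k$. If $w>0$ is adapted, the particle of a slot lies on an edge $e$ with probability proportional to $w(e)$. We put
\[
\bar w(x)=\tfrac12\big(w(x+\tfrac12e_k)+w(x-\tfrac12e_k)\big),\qquad
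\Box w(x)=2\bar w(x)-w\big(x+\tfrac{e_i-e_j}2\big)-w\big(x-\tfrac{e_i-e_j}2\big).
\]
Thus $\Box$ is the centred difference approximating $\partial_i\partial_j$. The last two edges lie in the columns adjacent to $x$, and we say that they \emph{face} $x$.

\begin{lem}\label{lem:flip}
Let $x$ be raised, let $\mathcal C$ be an adjacent column, and let $e$ be its edge facing $x$. Unless a frozen vertex blocks it, exactly one slot of $\mathcal C$ changes: it gains or loses an end vertex, which is an endpoint of $e$. For adapted $w$,
\[
\nabla_x\Pi_{\mathcal C}\sum_{y\in\mathcal C}\bar w(y)h(y)=\tfrac12w(e).
\]
In the blocked case no slot changes, and the left side is $0$.
\end{lem}

\begin{proof}
Let $e=(y^-,y^+)$ with $y^+=y^-+e_k$, and let $z\neq x$ be the other common neighbour of $y^\pm$. Before the flip the height of $y^+$ is determined, and after it that of $y^-$ is. When $x$ can be flipped, $e$ carries no particle, so exactly one of the edges $zy^\pm$ carries one. Accordingly $z$ allows exactly one of two moves: lowering $y^-$ before the flip, or raising $y^+$ after it. The other neighbours off the column allow that move as well. So either the slot ending at $y^-$ loses this vertex, which stays high, or the possibly empty slot beyond $y^+$ gains $y^+$.

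Consider a slot whose edges have weights $w_0,\dots,w_n>0$, with sum $W$. If the particle is on edge $a$, the sum of $\bar w$ over the high vertices is $\frac12w_a+\sum_{b>a}w_b-\frac12w_n$. Its mean is $\frac12(W-w_n)$, because $\sum_aw_a(\frac12w_a+\sum_{b>a}w_b)=\frac12W^2$. In the first case $e$ is the edge $n$, and after the flip the mean is
\[
\tfrac12(W-w_n-w_{n-1})+\tfrac12(w_{n-1}+w_n)=\tfrac12W.
\]
In the second case $W$ increases by $w(e)$ and $w_n$ is unchanged. In both cases the mean increases by $\frac12w(e)$. The case of general sign follows by linearity.
\end{proof}

For an interval $I$ of a $k$-column, put $D_I=\one_{\{I\text{ is a slot}\}}(1-\Pi_I)$. The indicator depends only on frozen heights and on the heights in the adjacent columns within distance $2$ of $I$. So $D_I$ is an orthogonal projection. Two of these projections commute unless the intervals are \emph{near}, by which we mean that they lie in adjacent columns at distance at most $2$. We define
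\[
\cD^k=2\sum_ID_I .
\]
This is a heat-bath version of the dynamics of \cite{LRS}. By the first part of Lemma \ref{lem:flip}, $\nabla_x\cD^kF(h)$ is a multiple of $\nabla_xF(h)$ minus a nonnegative combination of gradients of $F$. Hence $e^{-\tau\cD^k}$ preserves increasing functions. By the second part, for adapted $w\ge0$ and free $x$,
\begin{equation}\label{eq:wilson}
\nabla_x\cD^k[\bar w]\ge\Box w(x).
\end{equation}
Equality holds, for adapted $w$ of any sign, when neither adjacent slot is blocked.

We fix positive functions $g_k$ with $\partial_kg_k=Vg_k$ as follows. For $k=1,2$ we take $\gamma_k$ from Definition \ref{def:stable}, multiplied by the exponential of the appropriate primitive of $\pm V_1$, as a function of $t_3$. For $k=3$ we take any solution that is smooth off the jump lines. Replacing integrals along columns by Riemann sums gives adapted functions $w_k$ converging to $g_k$. For smooth $\Theta=\Theta(t_k/N)$,
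\begin{equation}\label{eq:box}
N^2\Box(\Theta w_k)=\Theta N^2\Box w_k-\Theta''w_k+O(|\Theta'|)+o(1).
\end{equation}
Off the jump lines, the left side converges locally uniformly to $\partial_i\partial_j(\Theta g_k)$. For $k=3$ we use these facts only off the jump lines. For $k=1,2$, \eqref{eq:box} holds uniformly on $R_N$, and stability says that $c\le N^2\Box w_k\le C$.

\begin{lem}\label{lem:contr}
Let $k\in\{1,2\}$. The following holds uniformly in the set of frozen vertices and in their heights.
\begin{enumerate}
\item If $\|\nabla F\|_\infty\le N^{-2}$, then $U=(\cD^k)^{-1}(F-\E F)$ has $|\nabla_xU|\le C$. If all free vertices lie on one side of a $k$-column at distance $Nd$ from $x$, then $|\nabla_xU|\le Cd$.
\item If the free vertices lie in a strip of $k$-columns of width $\delta N$, then $\cD^k$ has spectral gap at least $c(\delta N)^{-2}$.
\item Let $B$ be a box, possibly unbounded, and $x\notin NB$. Then $|\nabla_x\Pi_BF|\le CN\|\nabla F\|_\infty$ if $x$ is adjacent to $NB$, and $|\nabla_x\Pi_BF|\le\|\nabla F\|_\infty$ otherwise.
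\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:wilson}, the functions $C\cD^k[\bar w_k]\pm F$ are increasing. The operator $(\cD^k)^{-1}=\int_0^\infty e^{-\tau\cD^k}d\tau$, acting modulo constants, preserves this property. This gives $|\nabla_xU|\le C\bar w_k(x)$. For the second claim use $w=(1-e^{-bd})w_k$ instead, where $Nd$ is the distance to the given column. If $b$ is large, \eqref{eq:box} gives $N^2\Box w\ge c$.

If $\Box w\ge\lambda\bar w>0$, then $\cD^k[\bar w]-\lambda[\bar w]$ is increasing, and so is $e^{-\lambda\tau}[\bar w]-e^{-\tau\cD^k}[\bar w]$. Hence $e^{-\tau\cD^k}$ contracts the seminorm $\max|\nabla_xF|/\bar w(x)$ by $e^{-\lambda\tau}$, and the gap is at least $\lambda$. For (ii) take $w=w_k$ if $\delta$ is not small. Otherwise take $w=(2-\delta^{-2}t^2)w_k$, where $Nt$ is the distance to the middle of the strip.

For (iii), only the adjacent case needs proof. There is a $k\in\{1,2\}$ such that $NB$ lies strictly on one side of the $k$-column of $x$. Let the free vertices be those of $NB$, and let $w$ be the function used in (i) for this column. By Lemma \ref{lem:flip}, $\nabla_x\cD^k[\bar w]\ge-C/N$. So
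\[
\cD^k[\bar w]-cN^{-2}[1]+CN^{-1}h(x)
\]
is increasing in the heights on $NB\cup\{x\}$. Its image under $\Pi_B$ is therefore increasing in $h(x)$. As $\Pi_B\cD^k=0$, we get $\nabla_x\Pi_B[1]\le CN$. It remains to note that $\|\nabla F\|_\infty([1]+h(x))\pm F$ is increasing in the same heights.
\end{proof}

\subsection{Mobility and scores}

If $x$ can be raised, let $c^k_x=ab$, where $a$ and $b$ count the edges of its slot on the two sides of $x$. Otherwise let $c_x^k=0$. Then $c^k_x$ is the rate at which particles cross $x$ if each jumps to every allowed position on one side at rate one. Its mean under $\mu_\rho$ is \cite{CF,LT1}
\[
m_k=\frac{\sin(\pi\rho_i)\sin(\pi\rho_j)}{\pi\sin(\pi\rho_k)} .
\]
We regard $m_k$ as a function on $\cL$.

The columns adjacent to a slot carry no particle alongside it. By Proposition \ref{prop:law}, for compact $K\subset\cL$ and $x\in NK$,
\begin{equation}\label{eq:tail}
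\P(\text{a slot of length at least $n$ comes within distance $3$ of }x)\le Ce^{-cn}.
\end{equation}
Together with Theorem \ref{thm:local} and the ergodicity of $\mu_\rho$, this gives, for bounded $f$ supported in $K$,
\begin{equation}\label{eq:lln}
\sum_xf_xc_x^k\longrightarrow\int fm_k\quad\text{in }L^1(\P).
\end{equation}

Let $\psi$ be Lipschitz with compact support in $\cL$; if $k=3$, assume that this support avoids the jump lines. We define the \emph{score}
\[
Y_N^k(\psi)=\cD^k\big[\phi(\cdot/N)\,\bar w_k\big],\qquad\phi=\frac{\psi}{m_kg_k}.
\]
It measures the first-order change in the law when the surface is pushed up by $\psi$ through moves in direction $k$.

\begin{lem}\label{lem:score}
For test functions supported in a compact set $K\subset\cL$, the following holds.
\begin{enumerate}
\item $\limsup\|X_N(f)\|\le C\|f\|_{L^2}$. If $f$ is supported in a box $B\subset K$ of diameter $\delta$, then
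\[
\limsup\|(1-\Pi_B)X_N(f)\|\le C\delta\|f\|_{L^2}.
\]
\item Let $\phi$ be continuous, and let $\phi_N(x)=\phi(x/N)+o(1)$ uniformly, with support near $NK$. Suppose that $U$ is polynomially bounded, and that $|\nabla_xU|\le C$ for $x/N$ near $K$. Then
\[
\ip{\cD^k[\phi_N]}{U}=\sum_x\phi(x/N)\,\E[c^k_x\nabla_xU]+o(N^2).
\]
\item $\limsup\|Y^k_N(\psi)\|\le C\|\psi\|_{H^1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:tail}, $\sum_I\|D_IX_N(f)\|^2\le C\sum_xf_x^2$. This remains true when more vertices are frozen, since slots can only shrink. So (i) follows from Lemma \ref{lem:contr}(ii).

On a slot $I$ we have $\Cov([\phi_N],U)=\sum_{x\in I}\nabla_xU\,\Cov([\phi_N],h(x))$. For uniform weights and $\phi_N=1$, the last covariance is $ab/(2(a+b))$, and $x$ can be raised with probability $1/(a+b)$. By \eqref{eq:tail}, the variation of the weights and of $\phi_N$ along slots contributes $o(N^2)$. This proves (ii).

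For (iii), put $j_x=\bar w_k(x)\cD^kh(x)$ and $\phi_x=\phi(x/N)$. Then
\[
\|Y^k_N(\psi)\|^2=-\frac12\sum_{x,y}(\phi_x-\phi_y)^2\ip{j_x}{j_y}+\big\langle\cD^k[\phi^2\bar w_k],\cD^k[\bar w_k]\big\rangle .
\]
The product $\ip{D_Ih(x)}{D_Jh(y)}$ vanishes unless $x\in I$, $y\in J$, and $I,J$ are equal or near. So \eqref{eq:tail} gives $|\ip{j_x}{j_y}|\le Ce^{-c|x-y|}$ when $\phi_x\ne0$, and the first term is at most $C\|\nabla\phi\|_{L^2}^2+o(1)$. Outside an exponentially unlikely event, $\cD^k[\bar w_k]$ has gradient $\Box w_k=O(N^{-2})$ near the support of $\phi$. By (ii), the second term is at most $C\|\phi\|_{L^2}^2+o(1)$.
\end{proof}

The next lemma is the continuum counterpart of \eqref{eq:wilson}.

\begin{lem}\label{lem:special}
For smooth $\Theta$, the function $\chi=m_kg_k\Theta(t_k)$ satisfies $-L\chi=\partial_i\partial_j(g_k\Theta)$. For $k=1,2$ this holds on $\cL$, and $\chi\in W^{2,p}_{\rm loc}(\cL)$ for all $p<\infty$. For $k=3$ it holds off the jump lines.
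\end{lem}

\begin{proof}
Take $k=3$; the computation is symmetric in the directions. Put $a_l=\cot\pi\rho_l$, so that $\pi m_3=1/(a_1+a_2)$ and $a_3=(1-a_1a_2)/(a_1+a_2)$. For any $W^{2,p}$ function $H$ with slope in $\cT^\circ$, write $A=(1+a_1^2)\partial_1^2H+(1+a_2^2)\partial_2^2H$. Then
\[
m_3\EL(H)=\frac{A+2(1-a_1a_2)\partial_1\partial_2H}{(a_1+a_2)^2},\qquad
\partial_3m_3=-\frac{A+(2+a_1^2+a_2^2)\partial_1\partial_2H}{(a_1+a_2)^2}.
\]
Adding these gives $m_3\EL(H)=-\partial_1\partial_2H-\partial_3m_3$, a form of an identity in \cite{LT1}. With $g=g_3\Theta$ we have $\partial_3g=Vg$, so
\[
gm_3\,(\EL(H)-V)=-g\,\partial_1\partial_2H-\partial_3(gm_3).
\]
Replace the limit shape $H$ by $H+s\varphi$ with $\varphi\in C_c^\infty$, differentiate at $s=0$, and integrate. By \eqref{eq:EL} we get $\int gm_3L\varphi=-\int g\,\partial_1\partial_2\varphi$, as claimed. For $k=1,2$ the function $\partial_i\partial_j(g_k\Theta)$ is bounded, and elliptic regularity gives $W^{2,p}$.
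\end{proof}

\section{The Einstein relation}\label{sec:einstein}

In this section, we show that slowly varying observables do not distinguish between the three scores.

\begin{proposition}\label{prop:einstein}
If $\|\nabla F_N\|_\infty\le N^{-2}$, then $\ip{Y_N^k(\psi)-Y_N^1(\psi)}{F_N}\to0$ for $k=2,3$.
\end{proposition}

We smooth $F_N$ by resampling whole $1$-columns, and show that the gradient of the result does not depend, on average, on the local pattern. This rests on a spectral property of two adjacent columns.

Fix the heights outside two adjacent columns. Their undetermined vertices have two possible heights each. Write $x\preceq y$ if $y$ being high forces $x$ to be high; the configurations are then the down-sets of this order. Its connected components, the \emph{clusters}, are independent. Let $P$ and $P'$ be the conditional expectations that resample the first and the second column. They are tensor products over the clusters.

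\begin{lem}\label{lem:two}
\begin{enumerate}
\item On centred functions of any union of clusters, $P+P'\le\frac32+C/N$. Equivalently, $\|PP'\|\le\frac12+C/N$.
\item Consider uniform weights and a cluster in which no slot is blocked. On centred functions of this cluster, the largest eigenvalue of $P+P'$ is $\frac32$. It is simple, and its eigenfunction is the centred number of high vertices.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ be in the first column, and suppose that $|\nabla F|\le\bar w_1$. Then $\nabla_xPF=0$. By monotonicity and Lemma \ref{lem:flip},
\[
|\nabla_xP'F|\le\bar w_1(x)+\tfrac12w_1(e)\le(\tfrac32+C/N)\,\bar w_1(x).
\]
The second column is symmetric, and applying this to an eigenfunction gives (i). With $w=1$, the same computation shows that $\frac32$ is the largest eigenvalue in (ii) and that the volume is an eigenfunction.

Let $F$ be another eigenfunction for $\frac32$. After subtracting a multiple of the volume, $F$ is increasing and has a \emph{null} flip, meaning one with zero gradient. We show that all flips are null. For $x$ in the first column, $\frac32\nabla_xF=\nabla_xP'F$. This has two consequences, and the same holds with the columns exchanged.
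\begin{itemize}[itemsep=1pt]
\item[(a)] The gradient at $x$ depends only on the column of $x$.
\item[(b)] Suppose that a flip at $x$ is null, and take the larger version of the slot that it modifies. Then every flip in that slot is null, whatever the state of the other slots of that column.
\end{itemize}
By Lemma \ref{lem:flip}, each vertex has one \emph{partner}, the vertex that its flip adds to or removes from a slot. Partners are the only covering pairs in different columns. For partners $x\prec y$, call a configuration a \emph{station} if $x$ and then $y$ can be raised in it. The stations form an interval of the lattice of down-sets, so they are connected by flips. Every flip at $x$ agrees with some station on the column of $x$, and likewise for $y$.

By (b), at a station the flip at $x$ is null if and only if the subsequent flip at $y$ is null. Two stations that differ by one flip agree on one of the columns. By (a), if one flip at $x$ or $y$ is null, then all flips at $x$ and $y$ are null.

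Suppose this is so, and let $x'$ cover $x$ in the column of $x$. Take the down-set generated by $x'$ and the strict predecessors of $y$. In it $y$ can be raised, and the slot modified by this flip contains $x$ and $x'$. So $x'$ has a null flip by (b). If instead $y'$ covers $y$ in the column of $y$, regard vertices as cubes in $\Z^3$. The fourth corner $x'$ of the square through $x,y,y'$ lies between $x$ and $y'$, so it is undetermined. It covers $x$ and it is the partner of $y'$, which brings us back to the previous case. Covered vertices are treated symmetrically. As the cluster is connected, all flips are null.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:einstein}]
\emph{Step 1: smoothing.} We may assume that $F=F_N$ is centred, hence polynomially bounded. Choose a compact neighbourhood $K\subset\cL$ of $\supp\psi$, and freeze the vertices outside $NK$. Let $T_t$ be the identity minus the resampling of the $1$-column $t$, and put
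\[
\mathcal M=\sum_tT_t,\qquad S_t=T_t+T_{t+1},\qquad\tilde F=e^{-N\mathcal M}F .
\]
By the Efron--Stein inequality and \eqref{eq:tail}, $\ip F{\mathcal MF}\le\sum_I\|D_IF\|^2\le CN^{-2}$. The spectral theorem gives
\[
\|\tilde F-F\|^2\le CN^{-1},\qquad\ip{\tilde F}{\mathcal M\tilde F}\le CN^{-2},\qquad\|\mathcal M\tilde F\|^2\le CN^{-3}.
\]
The scores are bounded in $L^2$, so we may replace $F$ by $\tilde F$. The semigroup of $\mathcal M$ preserves increasing functions, and $\mathcal M[\bar w_1]=\frac12\cD^1[\bar w_1]$ is increasing. As in Lemma \ref{lem:contr}, $|\nabla_x\tilde F|\le CN^{-2}$ on $NK$.

The projections $T_t$ and $T_s$ commute when $|t-s|\ge2$. As in Knabe's method \cite{Kna}, we expand
\[
\mathcal M^2=\sum_tS_t(S_t-\tfrac12)+\sum_{|t-s|\ge2}T_tT_s .
\]
By Lemma \ref{lem:two}(i), the nonzero spectrum of $S_t$ lies in $[\frac12-C/N,2]$. So for each $\gamma>0$,
\begin{equation}\label{eq:bochner}
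\sum_t\|\one_{\{S_t\ge1/2+\gamma\}}\tilde F\|^2+\sum_{|t-s|\ge2}\|T_tT_s\tilde F\|^2\le C_\gamma N^{-3}.
\end{equation}

\emph{Step 2: second differences.} Fix a pattern $\omega$ in a finite window, in which a vertex $x$ and then a vertex $y$ can be raised. Put
\[
\Delta\tilde F=\begin{cases}\nabla_y\tilde F(h+\one_x)-\nabla_y\tilde F(h)&\text{if $y$ can also be raised first},\\ \nabla_y\tilde F(h+\one_x)-\nabla_x\tilde F(h)&\text{otherwise}.\end{cases}
\]
If $x$ and $y$ lie in a pair of adjacent columns, we require the window to contain their clusters, with a pair of adjacent determined vertices separating these from the rest on each side. Such separating pairs have positive probability under $\mu_\rho$, which is mixing, so they occur almost surely. We claim that for continuous $\phi$ supported in the interior of $K$,
\begin{equation}\label{eq:second}
\sum_u\phi(u/N)\,\E\big[\one_{\{\omega\text{ occurs at }u\}}\Delta_u\tilde F\big]\to0,
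\end{equation}
where $\Delta_u$ is the translate of $\Delta$ by $u$.

The expectation equals $\ip{r_u}{\tilde F}$, where $r_u$ is a bounded function of the translated window. It is centred given all heights other than the two that are raised. Hence distant translates are orthogonal, and the sum $r^t$ of $\phi(u/N)r_u$ over a column has $\|r^t\|^2\le CN$.

If the columns of $x$ and $y$ are at distance at least $2$, then $r^t$ is in the range of one of the projections $T_sT_{s'}$. By Cauchy--Schwarz and \eqref{eq:bochner}, the sum in \eqref{eq:second} is $O(N\cdot N^{-3/2})$.

Otherwise, condition on the outside of the two columns. Then $r_u=r_0r_1$, where $r_0$ is a centred function of the cluster of $x$, and $r_1$ is a function of the other clusters. Split $r_1$ into its mean and a centred part. On products of two centred factors, Lemma \ref{lem:two}(i) gives $\|PP'\|\le\frac14+o(1)$, so $S_t\ge\frac23$ there. The mean of $r_1$ vanishes if $y$ is in another cluster. If $y$ is in the cluster of $x$, then $r_0$ is orthogonal to the volume of the cluster, since $\Delta$ annihilates that volume. The weights on this fixed finite cluster tend to uniform ones. By Lemma \ref{lem:two}(ii), $r_0$ is therefore within $o(1)$ of the spectral subspace $\{S_t\ge\frac12+\gamma\}$, for some $\gamma>0$.

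The $o(1)$ remainders are centred functions of single clusters, so distant ones are orthogonal. Thus $r^t=r'+r''$, where $r'$ lies in $\{S_t\ge\frac12+\gamma\}$ with $\|r'\|^2\le CN$, and $r''$ is orthogonal to $\ker S_t$ with $\|r''\|^2=o(N)$. The terms $r'$ contribute $O(N^{-1/2})$ by \eqref{eq:bochner}. The terms $r''$ contribute $o(N)\ip{\tilde F}{\mathcal M\tilde F}^{1/2}=o(1)$. This proves \eqref{eq:second}.

\emph{Step 3: ergodicity.} Let $A$ be the event that the origin can be raised. By Theorem \ref{thm:local}, along a subsequence there is a bounded measurable function $v(z,h)$ such that, for all continuous $\phi$ as above and all local functions $a$,
\[
\sum_u\phi(u/N)\,\E\big[\one_A(\tau_uh)\,a(\tau_uh)\,\nabla_u\tilde F\big]\longrightarrow\int\phi(z)\,\mu_{\rho(z)}\big(\one_A\,a\,v(z,\cdot)\big)\,dz .
\]
Here $\tau_uh$ is the tiling seen from $u$. The measures $\mu_\rho$ are invariant under translations and flips. So \eqref{eq:second} says the following, for a.e.\ $z$ and $\mu_{\rho(z)}$-a.e.\ tiling. Assign to each flip in each finite modification of the tiling the value of $v$ seen from that flip. This value is unchanged by a commuting flip, and it is the same for two consecutive flips that do not commute.

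The slope is in $\cT^\circ$, so every cube of $\Z^3$ can be added in some finite modification. All flips that add a given cube are connected by commuting flips. Two cubes sharing a face can be added consecutively. Hence all flips have the same value. This value is a translation invariant function of the tiling, so by ergodicity $v(z,h)=v(z)$.

By Lemma \ref{lem:score}(ii), with $c^k_x$ truncated by means of \eqref{eq:tail}, we obtain $\ip{Y^k_N(\psi)}{\tilde F}\to\int\psi v$ for each $k$. Every subsequence has a further subsequence of this kind, and the proposition follows.
\end{proof}

\section{The Gaussian free field: interior equation and boundary condition}\label{sec:gff}

In this section, we prove Theorem \ref{thm:gff}. Fix a non-principal ultrafilter on $\mathbb N$. It suffices to prove each convergence along every such ultrafilter. Let $\mathscr H$ be the Hilbert space of $L^2$-bounded sequences of centred real random variables, with the limit of the covariances as inner product, modulo null sequences. We drop the index $N$ for elements of $\mathscr H$. The operators $\Pi_B$ act on $\mathscr H$ as orthogonal projections. Let $\sS\subset\mathscr H$ be the closure of the set of sequences with $\|\nabla F_N\|_\infty=O(N^{-2})$.

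\subsection{The interior equation}

\begin{proposition}\label{prop:interior}
For $\psi\in C_c^\infty(\cL)$, the element $Z=Y^1(\psi)+X(L\psi)$ is orthogonal to $\sS$.
\end{proposition}

\begin{proof}
By a partition of unity we may assume that $\psi$ is supported in a box $B_0$, and that a larger concentric box $B_1$ has closure in $\cL$. Let $\hat Z$ be the projection of $Z$ onto $\sS$. We show that $\hat Z$ is almost unaffected by resampling small boxes, and deduce that it vanishes.

\emph{Step 1: reduction to one box.} Let $B$ be a box, possibly unbounded, and let $B'$ be obtained by moving its sides outwards by a fixed amount. Suppose that
\begin{equation}\label{eq:atom}
|\ip ZW|\le\eps\|W\|\quad\text{for all }W\in\sS\text{ with }\Pi_{B'}W=0 .
\end{equation}
We claim that $\|(1-\Pi_B)\hat Z\|\le\eps$. Let $\bar\Pi$ be the average of the projections of the boxes between $B$ and $B'$, obtained by moving all sides together. Each vertex is adjacent to a fraction $O(1/N)$ of these boxes, so $\bar\Pi$ preserves $\sS$ by Lemma \ref{lem:contr}(iii). Thus $W=(1-\bar\Pi)\hat Z$ is allowed in \eqref{eq:atom}. Since $0\le1-\bar\Pi\le1$,
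\[
\|W\|^2\le\ip{\hat Z}W=\ip ZW\le\eps\|W\| .
\]
Hence $\|(1-\Pi_B)\hat Z\|^2\le\ip{\hat Z}W\le\eps^2$, as claimed.

If $B'$ is at positive distance from $\supp\psi$, then \eqref{eq:atom} holds with $\eps=0$. Indeed, by \eqref{eq:tail}, $Z$ is then a function of the heights outside $B'$, up to an exponentially small error.

\emph{Step 2: small boxes.} Let $B\subset B'\subset B''\subset B_1$ be concentric boxes whose sides and margins are of order $\delta$. Let $\chi=\sum_k\chi_k$ with $\chi_k=m_kg_k\Theta_k(t_k)$, where $\chi_3=0$ unless $B''$ avoids the jump lines. Put $r=\psi-\chi$ and
\[
e_B=\|D^2r\|_{L^2(B'')}+\delta^{-1}\|\nabla r\|_{L^2(B'')}+\delta^{-2}\|r\|_{L^2(B'')} .
\]
We claim that \eqref{eq:atom} holds with $\eps=C\delta e_B$.

Take a cutoff $\zeta$ supported in $B''$, equal to $1$ on a neighbourhood of $B'$, with $|\nabla\zeta|\le C/\delta$. Write $\psi=\sum_k\zeta\chi_k+\zeta r+(1-\zeta)\psi$. The score of the last term is orthogonal to $W$, as in Step 1. By Proposition \ref{prop:einstein},
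\[
\ip{Y^1(\zeta\chi_k)}W=\ip{Y^k(\zeta\chi_k)}W.
\]
Consider the event that every $k$-column passing close to $NB'$ carries particles on both sides of it, within the region where $\zeta=1$. This event depends only on the heights outside $NB'$, and it fails with exponentially small probability. On it, equality holds in \eqref{eq:wilson}, so $Y^k_N(\zeta\chi_k)$ has gradient $\Box(\Theta_kw_k)$ throughout $NB'$. By Lemma \ref{lem:special} and Lemma \ref{lem:score}(i),
\[
\ip{Y^k(\zeta\chi_k)}W=-\ip{X(\one_{B'}L\chi_k)}W .
\]
Also $\ip{X(L\psi)}W=\ip{X(\one_{B'}L\psi)}W$. Altogether,
\[
\ip ZW=\ip{Y^1(\zeta r)}W+\ip{(1-\Pi_{B'})X(\one_{B'}Lr)}W .
\]
Parts (iii) and (i) of Lemma \ref{lem:score} bound both terms by $C\delta e_B\|W\|$.

\emph{Step 3: approximation.} For a grid of such boxes with bounded overlap, we can choose the functions $\chi$ so that
\begin{equation}\label{eq:approx}
\sum_Be_B^2\to0\qquad(\delta\to0).
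\end{equation}
To see this, fix $\kappa>0$, and let $z$ be the centre of $B$. The three forms $t_k^2$ span the quadratic forms on the plane. So, off the jump lines, the functions $m_kg_k\,(t_k-t_k(z))^n$ with $k\le3$ and $n\le2$ span all Taylor polynomials of degree two at $z$. If $z$ is at distance at least $\kappa$ from the jump lines, we match $\psi$ to second order and get $e_B\le C_\kappa\delta^2$. These boxes contribute $O(C_\kappa^2\delta^2)$ to the sum.

For the other boxes we use only $k=1,2$ and $n\le1$. These functions are $C^1$ and $W^{2,p}$, and they span the Taylor polynomials of degree one. So we can match the averages of $\psi$ and $\nabla\psi$ over $B''$ with bounded coefficients. By Poincar\'e's inequality, $e_B\le C\|D^2r\|_{L^2(B'')}$. The contribution of these boxes is at most the integral of a fixed integrable function over the $2\kappa$-neighbourhood of the jump lines. Letting $\delta\to0$ and then $\kappa\to0$ proves \eqref{eq:approx}.

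\emph{Step 4: decomposition of a test function.} Let $F$ be centred, with bounded variance and $\|\nabla F\|_\infty\le N^{-2}$. Put $U=(\cD^1)^{-1}F$. By Lemma \ref{lem:contr},
\[
\|\nabla U\|_\infty\le C,\qquad\sum_I\|D_IU\|^2\le CN^2 .
\]
Take smooth partitions of unity $(\alpha_a)$ and $(\beta_b)$ in the variables $t_1$ and $t_2$. Each consists of bumps of width $\delta$ covering a neighbourhood of the side of $B_0$, and of two outer functions supported on half-lines. Their derivatives are $O(1/\delta)$, and they vanish outside a compact part of the interior of the side of $B_1$. Let $(\phi_n)$ consist of the two outer functions $\alpha_a$ and of the products $\alpha_a\beta_b$ with $\alpha_a$ a bump. Write $\phi_n(I)$ for the value at the rescaled midpoint of $I$, and put
\[
F_n=2\sum_I\phi_n(I)D_IU,\qquad\text{so that}\quad F=\sum_nF_n .
\]
Let $B_n$ be a box containing the $\delta$-neighbourhood of $\supp\phi_n$, with margins $O(\delta)$. A slot with $\phi_n(I)\neq0$ lies in $NB_n$, unless it meets $NB_1$ and has length at least $c\delta N$. The latter is exponentially unlikely. So $\Pi_{B_n}F_n=0$ in $\mathscr H$, once we know that $F_n$ is bounded.

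We bound these norms by the IMS localization formula \cite{Sim}. Add to the family the function $(2-\sum_n\phi_n^2)^{1/2}$, and let $d(I,J)$ be the sum of $(\phi(I)-\phi(J))^2$ over the enlarged family. Then
\[
\sum_n\|F_n\|^2\le2\|F\|^2-2\sum_{I,J}d(I,J)\ip{D_IU}{D_JU}.
\]
Commuting pairs have $\ip{D_IU}{D_JU}\ge0$ and may be dropped. For near pairs that avoid $NB_1$, only the variation in $t_1$ matters, so $d(I,J)\le C(\delta N)^{-2}$. Each slot is near to boundedly many slots, since each slot has a particle and there are no particles alongside a slot. These pairs therefore contribute at most $C(\delta N)^{-2}\sum_I\|D_IU\|^2\le C\delta^{-2}$. For the remaining near pairs, $d(I,J)\le C(|I|+|J|)^2(\delta N)^{-2}$ and $|D_IU|\le C|I|$. By \eqref{eq:tail} they also contribute at most $C\delta^{-2}$. Hence $\sum_n\|F_n\|^2\le C\delta^{-2}$.

The unbounded boxes $B_n$ are at positive distance from $\supp\psi$. By Steps 1 and 2,
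\[
|\ip ZF|=\Big|\sum_n\ip{(1-\Pi_{B_n})\hat Z}{F_n}\Big|\le C\Big(\sum_B\delta^2e_B^2\Big)^{1/2}\delta^{-1}.
\]
This tends to zero by \eqref{eq:approx}.
\end{proof}

\subsection{The boundary condition}

Let $F$ be a sequence with bounded variance and $\|\nabla F_N\|_\infty=O(N^{-2})$. For $k=1,2$ write $F-\E F=\cD^kU$. For continuous $a$, Lemma \ref{lem:contr}(i), Lemma \ref{lem:score}(ii) and \eqref{eq:lln} give $|\ip{X(a)}F|\le C\int|a|m_k$. So there is a function $u_F$ on $\cL$ with
\begin{equation}\label{eq:dom}
\ip{X(a)}F=\int a\,u_F,\qquad|u_F|\le C\min(m_1,m_2).
\end{equation}
By Lemma \ref{lem:score}(i), the first identity extends to bounded $a$ with compact support. If $\Omega$ is a box, Lemma \ref{lem:contr}(i) gives in addition
\begin{equation}\label{eq:dombox}
|u_F|\le C\min(m_1d_1,m_2d_2),
\end{equation}
where $d_k$ is the distance to the sides parallel to $e_k$.

We have $m_1m_2=\pi^{-2}\sin^2(\pi\rho_3)$ and $m_1/m_2=\sin^2(\pi\rho_2)/\sin^2(\pi\rho_1)$. It follows that $\min(m_1,m_2)$ is bounded, and that it tends to zero as the slope approaches $\partial\cT$. This is the source of the Dirichlet condition.

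\begin{lem}\label{lem:liouville}
Let $Lv=0$ on $\cL$ in the sense of distributions. Suppose that $\Omega$ is a lattice polygon and $v$ obeys the bound in \eqref{eq:dom}, or that $\Omega$ is a box and $v$ obeys \eqref{eq:dombox}. Then $v=0$.
\end{lem}

\begin{proof}
The coefficients of $L$ are locally Lipschitz, so $v$ is a continuous weak solution. Suppose that $s=\sup v>0$. On $\{v>s/2\}$ the slope lies in a compact convex set $\cK\subset\cT^\circ$. Take $z_n$ with $v(z_n)\to s$, and let $r_n$ be the radius of the largest disc around $z_n$ contained in $\cL\cap\{v>s/2\}$. We may assume that $r_n\to0$. Otherwise $v$ attains its maximum, so it is constant on a component of $\cL$, and we can take $z_n$ tending to the boundary of that component.

Rescale $\Omega$, $H$ and $v$ around $z_n$ by $r_n$, obtaining $\Omega_n$, $H_n$ and $v_n$. Along a subsequence $\Omega_n$ converges to a plane, a half-plane or a sector $\Omega_\infty$, and $H_n\to H_\infty$ locally uniformly. If $\Omega$ is a box, then $\Omega_\infty$ is the plane, because \eqref{eq:dombox} keeps $z_n$ away from $\partial\Omega$.

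The function $H_\infty$ is a local minimizer of $\int\sigma$. Indeed, let $\hat H$ be a competitor in a disc, and let $\tilde H_n$ be $H_n$ truncated between $\hat H-\eps$ and $\hat H+\eps$. For large $n$ this is a competitor for $H_n$, whose profile is $O(r_n)$. The pair $(\tilde H_n,\ \hat H+H_n-\tilde H_n)$ has the same gradients as $(H_n,\hat H)$, up to exchange. So $\int\sigma$ at $\hat H+H_n-\tilde H_n$ exceeds its value at $\hat H$ by at most $o(1)$. Let $n\to\infty$ and then $\eps\to0$, and use lower semicontinuity.

Let $E\subset\Omega_\infty$ be the set of points having a neighbourhood on which $H_n$ is liquid for large $n$ and $v_n\to s$ uniformly. It is open, and by Harnack's inequality for $s-v_n$ it contains the unit disc. The slope of $H_\infty$ lies in $\cK$ on $E$.

Let $y\in\Omega_\infty$ be a limit point of $E$. De Silva and Savin \cite[Theorem 4.1]{DS} proved that the gradient of a minimizer of $\int\sigma$ is continuous in the interior of the domain, as a map into $\cT$ with $\partial\cT$ collapsed to a point. So $H_\infty$ is $C^1$ near $y$, with slope in $\cT^\circ$. It is therefore flat in a small box around $y$, and so is $H_n$ for large $n$. By (F) and Harnack's inequality, $y\in E$. Hence $E=\Omega_\infty$.

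If $\Omega_\infty$ is the plane, this contradicts the maximality of $r_n$. Otherwise the slope of $H_\infty$ stays in $\cK$ up to a side parallel to some $e_k$. This contradicts $\rho_k=0$ along that side. So $v\le0$, and the same argument applies to $-v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gff}]
Bounded variance is Lemma \ref{lem:score}(i). Let $f$ be bounded with compact support in $\cL$, and let $\psi\in C_c^\infty(\cL)$. Put $F=e^{i\tau X_N(f)}$ and $\Phi(\tau)=\lim\E F$. We extend the inner product bilinearly to complex sequences. We have $\nabla_xF=i\tau f_xF+O(N^{-4})$. By Lemma \ref{lem:score}(ii) and \eqref{eq:lln},
\[
\ip{Y^1(\psi)}{X(f)}=\int f\psi,\qquad\ip{Y^1(\psi)}F=i\tau\Phi(\tau)\int f\psi .
\]
Both $X(f)$ and the real and imaginary parts of $F-\E F$ lie in $\sS$. So Proposition \ref{prop:interior} gives
\begin{equation}\label{eq:final}
-Lu_{X(f)}=f,\qquad-Lu_F=i\tau\Phi(\tau)f\qquad\text{on }\cL .
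\end{equation}
The characteristic functions of $X_N(f)$ have uniformly bounded second derivatives, so $\Phi'(\tau)=i\int fu_F$.

For (ii), take $f=L\psi$. Then \eqref{eq:final} gives $\Phi'=\tau\Phi\int\psi L\psi$. So the limit is Gaussian with variance $-\int\psi L\psi$, and joint convergence follows by linearity.

For (i), first let $f\ge0$. By the FKG inequality $u_{X(f)}\ge0$, so $Gf$ exists and $0\le Gf\le u_{X(f)}$. Thus $Gf$ obeys the bound in \eqref{eq:dom}, and also \eqref{eq:dombox} if $\Omega$ is a box. By linearity this holds for all $f$. Lemma \ref{lem:liouville} and \eqref{eq:final} now give
\[
u_{X(f)}=Gf,\qquad u_F=i\tau\Phi(\tau)\,Gf .
\]
The first identity is the convergence of covariances. The second gives $\Phi'=-\tau\Phi\int fGf$, so $X_N(f)$ converges to a centred Gaussian of variance $\int fGf$. Since $f$ is arbitrary, the finite-dimensional distributions converge.
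\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Agg} A.~Aggarwal, \emph{Universality for lozenge tiling local statistics}, Ann. of Math. 198 (2023); arXiv:1907.09991.
\bibitem{Ahn} A.~Ahn, \emph{Global universality of Macdonald plane partitions}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).
\bibitem{ARV} A.~Ahn, M.~Russkikh and R.~Van Peski, \emph{Lozenge tilings and the Gaussian free field on a cylinder}, arXiv:2105.00551.
\bibitem{BO} D.~Betea and A.~Occelli, \emph{Discrete and continuous Muttalib--Borodin processes: the hard edge}, Ann. Inst. Henri Poincar\'e D.
\bibitem{BGG} G.~Borot, V.~Gorin and A.~Guionnet, \emph{Macroscopic asymptotics in discrete beta-ensembles and random tilings}, arXiv:2601.16377.
\bibitem{BG} A.~Bufetov and V.~Gorin, \emph{Fourier transform on high-dimensional unitary groups with applications to random tilings}, Duke Math. J. 168 (2019).
\bibitem{CF} S.~Chhita and P.~L.~Ferrari, \emph{A combinatorial identity for the speed of growth in an anisotropic KPZ model}, Ann. Inst. Henri Poincar\'e D 4 (2017).
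\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001).
\bibitem{DS} D.~De Silva and O.~Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. 151 (2010).
\bibitem{DK} E.~Dimitrov and A.~Knizel, \emph{Log-gases on a quadratic lattice via discrete loop equations and $q$-boxed plane partitions}, arXiv:1710.01709.
\bibitem{GH} V.~Gorin and J.~Huang, \emph{Dynamical loop equation}, Ann. Probab. 52 (2024).
\bibitem{H20} J.~Huang, \emph{Height fluctuations of random lozenge tilings through nonintersecting random walks}, arXiv:2011.01751.
\bibitem{H26} J.~Huang, \emph{Height fluctuation for lozenge tilings of polygons}, arXiv:2609.04789.
\bibitem{HMO} J.~Husson, G.~Mazzuca and A.~Occelli, \emph{Discrete and continuous Muttalib--Borodin process: large deviations and limit shape analysis}, arXiv:2505.23164.
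\bibitem{Ken} R.~Kenyon, \emph{Height fluctuations in the honeycomb dimer model}, Comm. Math. Phys. 281 (2008).
\bibitem{KO} R.~Kenyon and A.~Okounkov, \emph{Limit shapes and the complex Burgers equation}, Acta Math. 199 (2007).
\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).
\bibitem{Kna} S.~Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets}, J. Stat. Phys. 52 (1988).
\bibitem{LT1} B.~Laslier and F.~L.~Toninelli, \emph{Hydrodynamic limit equation for a lozenge tiling Glauber dynamics}, Ann. Henri Poincar\'e 18 (2017).
\bibitem{LT2} B.~Laslier and F.~L.~Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, Comm. Math. Phys. 358 (2018).
\bibitem{LRS} M.~Luby, D.~Randall and A.~Sinclair, \emph{Markov chain algorithms for planar lattice structures}, SIAM J. Comput. 31 (2001).
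\bibitem{NS} A.~Naddaf and T.~Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. 183 (1997).
\bibitem{OR} A.~Okounkov and N.~Reshetikhin, \emph{Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram}, J. Amer. Math. Soc. 16 (2003).
\bibitem{Pet} L.~Petrov, \emph{Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field}, Ann. Probab. 43 (2015).
\bibitem{Sav} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem{She} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).
\bibitem{Sim} B.~Simon, \emph{Semiclassical analysis of low lying eigenvalues I}, Ann. Inst. H. Poincar\'e Sect. A 38 (1983).
\bibitem{Wil} D.~B.~Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).
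\end{thebibliography}

\end{document}
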